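\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\setlist[enumerate]{label=\textup{(\roman*)},noitemsep,topsep=2pt}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\widetilde{\mathcal{O}}}
\newcommand{\reach}{\rightsquigarrow}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\In}{\operatorname{In}}
\let\le\leqslant
\let\ge\geqslant

\begin{document}

\title[Reachability in planar digraphs]
{Reachability in planar digraphs:\\ Optimal space and fast deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{68P05, 05C10, 05C85}
\keywords{Planar digraph, reachability oracle, succinct data structure,
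decremental algorithm}

\begin{abstract}
Up to isomorphism, the reachability relation of an $n$-vertex planar digraph
carries $\Theta(n)$ bits of information. The smallest published oracle with
constant query time occupies $\Theta(n\log n)$ bits [Holm, Rotenberg and
Thorup, FOCS 2015]. We close this gap: constant query time is possible within
$o(n)$ bits of the information-theoretic minimum. We also show that
reachability between all pairs of vertices can be maintained under arc
deletions in near-linear expected total time, with polylogarithmic time per
query. The best published query time at this update cost is $\Ot(\sqrt n)$
[Karczmarz, SODA 2018]. Both results come from short descriptions of the set
of vertices on a face that an arbitrary vertex can reach.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Reachability oracles and their size}

Digraphs have no loops or parallel arcs, and logarithms are binary. We work on
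a word RAM with words of $\Theta(\log n)$ bits, where $n$ is the number of
vertices of the input. The notation $\Ot$ hides powers of $\log n$.

A \emph{reachability oracle} for a digraph is a data structure that decides,
for given vertices $u$ and $v$, whether there is a directed path from $u$ to
$v$. For planar digraphs, Thorup~\cite{Tho04} obtained constant query time with
$\Oh(n\log n)$ words. In 2015, Holm, Rotenberg and Thorup~\cite{HRT15} reduced
the space to $\Oh(n)$ words, that is, to $\Oh(n\log n)$ bits.

If the names of the vertices are prescribed, then directed paths already
require $\log n!$ bits. This is the cost of the names. As is customary for
succinct data structures, we let the oracle number the vertices. Let $q_n$ be
the number of isomorphism types of reachability relations of planar digraphs
on $n$ vertices. Then $\log q_n-\Oh(1)$ bits are necessary, and
$\log q_n=\Oh(n)$ by Tur\'an's encoding of planar graphs~\cite{Tur84}.

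Such counting bounds have been met in two neighboring settings. Munro and
Nicholson~\cite{MN16} store an arbitrary poset in $n^2/4+o(n^2)$ bits and
compare its elements in constant time. Blelloch and Farzan~\cite{BF10} store a
planar graph in asymptotically optimal space and answer local queries, such as
adjacency, in constant time. This leaves the following question.

\begin{problem}\label{prob:space}
Do planar digraphs have reachability oracles with $\Oh(n)$ bits and constant
query time?
\end{problem}

Our first main theorem answers it, with the best possible leading term.

\begin{theorem}\label{thm:succinct}
Given a planar digraph on $n$ vertices, one can compute in time $\Ot(n)$ a
numbering of its vertices by $1,\dots,n$ and a reachability oracle that has
constant query time and occupies
\[
  \log q_n+o(n)
\]
bits.
\end{theorem}

\subsection{Deleting arcs}

An oracle is \emph{decremental} if it supports arc deletions, given online and
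interleaved with the queries. Diks and Sankowski~\cite{DS07} handle deletions,
queries and insertions that respect a plane embedding in time $\Ot(\sqrt n)$
each. Italiano, Karczmarz, \L\k{a}cki and Sankowski~\cite{IKLS17} showed that
strong components and reachability from one fixed source can be maintained in
a planar digraph under deletions in total time $\Ot(n)$.

For queries between arbitrary pairs, Karczmarz~\cite{Kar18} obtained total
update time $\Ot(n)$ with query time $\Ot(\sqrt n)$. His structure is a
component of the recent fully dynamic algorithm of Karczmarz and
W\l odarczyk~\cite{KW26}. Faster queries are available at a polynomial increase
in the update time. For example, Karczmarz and Zheng~\cite{KZ25} achieve
constant query time with total update time $\Ot(n^{2-1/h})$ in
$K_h$-minor-free digraphs.

\begin{problem}\label{prob:deletions}
Do planar digraphs have decremental reachability oracles with total update
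time $\Ot(n)$ and polylogarithmic query time?
\end{problem}

Our second main theorem gives a positive answer.

\begin{theorem}\label{thm:decremental}
Planar digraphs on $n$ vertices have a randomized decremental reachability
oracle whose answers are always correct, and such that:
\begin{enumerate}
\item the initialization and all deletions together take expected time
$\Ot(n)$;
\item with probability at least $1-n^{-c}$, for any constant $c$ fixed in
advance, every query takes time $\Oh(\log^{14}n)$.
\end{enumerate}
\end{theorem}

The deletions may depend on the answers to earlier queries. These answers are
determined by the digraph, so the sequence of deletions is still independent of
our random choices. We have not tried to optimize the exponents, and we do not
treat insertions.

Section~\ref{sec:bottleneck} draws a consequence for bottleneck paths, and
Section~\ref{sec:background} collects the results that we quote. Both proofs
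cut the digraph into pieces and ask which boundary vertices of a piece are
reachable from a given vertex. When that vertex is itself on the boundary, the
answer has a well-known interval structure~\cite{Sub93,DS07,IKLS17}. We need to
start anywhere in the piece, and Section~\ref{sec:face} provides the two lemmas
that allow this. The proofs of the theorems are completed in
Sections~\ref{sec:succinct} and~\ref{sec:decremental}.

\section{Bottleneck paths and deletions}\label{sec:bottleneck}

Suppose that the arcs have capacities. The \emph{bottleneck value} of a pair
$(u,v)$ of distinct vertices is the maximum, over directed paths from $u$ to
$v$, of the least capacity on the path. There is a standard reduction from
bottleneck queries to decremental reachability; see, e.g.,~\cite{KZ25}.

Delete the arcs in order of nondecreasing capacity. For each memory cell,
record the values written to it and the times of writing. Any earlier state of
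the oracle can then be read with logarithmic overhead. If $u$ reaches $v$
initially, then binary search finds the deletion after which it no longer does.
The capacity of that arc is the bottleneck value. So
Theorem~\ref{thm:decremental} yields the following.

\begin{corollary}
A planar digraph with arc capacities can be preprocessed in expected time and
space $\Ot(n)$ so that, with high probability, every bottleneck value can be
found exactly in polylogarithmic time.
\end{corollary}

\section{Notation and Background Material}\label{sec:background}

We write $u\reach_D v$ if the digraph $D$ has a directed path from $u$ to $v$,
where $u=v$ is allowed. A set of vertices of a plane graph is \emph{facial} if
some face is incident with all of them.

Let $G$ be the input digraph. We may assume that $n$ is large. Draw the
underlying graph of $G$ in the plane and extend it to a triangulation
$G^\triangle$. A \emph{piece} is a subgraph of $G^\triangle$ formed by a set of
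edges. We also view a piece as a digraph, whose arcs are the arcs of $G$ that
lie on its edges. Deleting an arc does not remove the underlying edge.

We use two forms of the separator decomposition of Klein, Mozes and
Sommer~\cite{KMS13}. A \emph{division} is a family of pieces with union
$G^\triangle$. The \emph{boundary} $\partial P$ of a member $P$ consists of the
vertices that it shares with other members.

\begin{theorem}[\cite{KMS13}]\label{thm:division}
Let $r_2$ be sufficiently large and let $2r_2\le r_1\le n$. In linear time one
can find divisions $\mathcal R_1$ and $\mathcal R_2$ such that:
\begin{enumerate}
\item $\mathcal R_i$ has $\Oh(n/r_i)$ pieces, each with $\Oh(r_i)$ vertices;
\item the boundary of each piece of $\mathcal R_i$ has size $\Oh(\sqrt{r_i})$
and is a union of $\Oh(1)$ facial sets of that piece;
\item $\mathcal R_2$ is partitioned into groups whose unions are the pieces of
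$\mathcal R_1$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{KMS13}; see \cite{IKLS17}]\label{thm:tree}
In time $\Ot(n)$ one can find a binary tree of pieces, of depth $\Oh(\log n)$,
with the following properties. The root is $G^\triangle$, every leaf has
$\Oh(1)$ edges, and every other piece is the union of its two children. Put
$\partial G^\triangle=\emptyset$, and for a piece $B$ with parent $A$ and
sibling $B'$ put $\partial B=V(B)\cap(V(B')\cup\partial A)$. Then every
$\partial A$ is a union of $\Oh(1)$ facial sets of $A$, and
\[
  \sum_A\bigl(|E(A)|+|\partial A|^2\bigr)=\Ot(n).
\]
\end{theorem}

We also need three data structures.

\begin{theorem}[Thorup~\cite{Tho04}]\label{thm:labels}
The vertices of an $N$-vertex planar digraph can be given labels of
$\Oh(\log^2N)$ bits, in near-linear time, so that reachability from $u$ to $v$
can be decided in constant time from the labels of $u$ and $v$.
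\end{theorem}

\begin{theorem}[Raman, Raman and Satti~\cite{RRS07}]\label{thm:rank}
A binary string of length $N$ with $t$ ones can be stored in
$\log\binom Nt+o(N)$ bits so that, in constant time, one can count the ones in
a prefix and locate the $i$-th one or the $i$-th zero.
\end{theorem}

\begin{theorem}[Italiano, Karczmarz, \L\k{a}cki and
Sankowski~\cite{IKLS17}]\label{thm:scc}
The strong components of an $N$-vertex planar digraph can be maintained
explicitly and deterministically under arc deletions in total time
$\Oh(N\log^2N\log\log N)$.
\end{theorem}

We give names to strong components. When a component splits, a largest part
keeps the name and the other parts get new names. A vertex is then
\emph{renamed} only $\Oh(\log N)$ times.

Finally, we record how a path travels between pieces.

\begin{proposition}\label{pro:exit}
Consider a family of pieces with union $U$, in which $\partial P$ contains
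every vertex that $P$ shares with another member. Let $P,P'$ be members, and
let $u\in V(P)$ and $v\in V(P')$ satisfy $u\reach_U v$. Then at least one of
the following holds:
\begin{enumerate}
\item $P=P'$ and $u\reach_P v$;
\item $u\reach_P x\reach_U x'\reach_{P'}v$ for some $x\in\partial P$ and
$x'\in\partial P'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that (i) fails, and take a path from $u$ to $v$. Let $x$ be the end of
its longest initial segment in $P$. Either the next arc lies in another member,
or $x=v$ and $P\ne P'$. In both cases $x$ lies in two members. On the subpath
from $x$ to $v$, let $x'$ be the start of the longest final segment in $P'$.
Either the preceding arc lies in another member, or $x'=x$. So $x'$ also lies
in two members.
\end{proof}

\section{What a Vertex Can Reach on a Face}\label{sec:face}

Throughout this section, $D$ is a plane digraph and $X$ is a facial set of
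$b\ge1$ vertices. For a vertex $u$ of $D$, let
\[
  T(u)=\{x\in X: u\reach_D x\}.
\]
Draw a new vertex $z$ in a face incident with all of $X$, and join it to the
vertices of $X$ without crossings. We identify $X$ with $\{0,\dots,b-1\}$,
following the cyclic order of the edges at $z$.

\subsection{Hubs}

Our first description of $T(u)$ uses a bounded number of vertices from one set
of size $\Oh(b^{3/2})$. The point is that the exponent is below $2$, since a
piece with $b$ boundary vertices typically has about $b^2$ vertices. The proof
uses regions bounded by a few directed paths, as in Thorup's
oracle~\cite{Tho04}, and a tree partition in the style of
Frederickson~\cite{Fre97}.

\begin{proposition}\label{pro:partition}
Let $w\ge1$. A tree of maximum degree at most $3$ with $t$ marked nodes can be
partitioned into $\Oh(1+t/w)$ subtrees, each having at most $w$ marked nodes
and at most $3$ edges leaving it.
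\end{proposition}

\begin{proof}
Root the tree and process it upwards. Whenever more than $w$ marked nodes
remain in the subtree of the current node, select the node and discard that
subtree. At most $t/w$ nodes are selected. Next select all nodes of degree $3$
in the smallest subtree containing the selected nodes. This at most doubles
their number. The parts are the selected nodes, as singletons, and the
components left when they are removed. Each such component has at most $w$
marked nodes and at most two edges leaving it.
\end{proof}

\begin{lemma}\label{lem:hubs}
There is a set $K$ of $\Oh(b^{3/2})$ vertices, with $X\subseteq K$, such that
every vertex $u$ of $D$ has a set $\Out(u)\subseteq K$ of at most $21$
vertices, all reachable from $u$, with
\[
  T(u)=\bigcup_{h\in\Out(u)}T(h).
\]
These sets can be found in polynomial time.
\end{lemma}

\begin{proof}
Vertices that do not reach $X$ get $\Out(u)=\emptyset$, and we delete them. We
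may assume that at least two vertices remain. Direct the edges at $z$ towards
$z$, and take a spanning tree $F$ with all arcs directed towards $z$. Extend
the underlying plane graph to a triangulation. The edges outside $F$ form a
spanning tree $F^*$ of the dual graph, of maximum degree at most $3$.

Let $Z$ be a subtree of $F^*$. An edge of $F^*$ leaving $Z$ is dual to an edge
$e$ outside $F$. Take the two paths of $F$ from the ends of $e$ to $z$, and
remove $z$ from them. The directed paths of $D$ obtained in this way are the
\emph{sides} of $Z$. They have the following property.
\begin{itemize}
\item[$(*)$] If $u$ is incident with a face in $Z$ and $x$ is incident with a
face $f\notin Z$, then every path of $D$ from $u$ to $x$ meets a side of $Z$.
\end{itemize}
Indeed, some edge leaving $Z$ separates $Z$ from $f$ in $F^*$. The fundamental
cycle of the corresponding edge $e$ separates $f$ from all faces of $Z$. So the
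path contains a vertex of this cycle, and that vertex is not $z$.

Assign each vertex of $X$ to an incident face, and mark the faces used. A face
receives at most three vertices. Let $w=\lceil\sqrt b\rceil$. By
Proposition~\ref{pro:partition}, split $F^*$ into $\Oh(w)$ \emph{coarse} parts,
each with at most $w$ marked faces and at most $6$ sides. Apply the proposition
again, with parameter $1$, to split each coarse part into $\Oh(w)$ \emph{fine}
parts. Each fine part has at most one marked face and at most $12$ sides.

Let $K$ consist of $X$ and the following vertices, whenever they exist:
\begin{enumerate}
\item for each side $Q$ of a coarse part and each $x\in X$, the last vertex of
$Q$ that reaches $x$;
\item for each side $Q$ of a fine part and each $x\in X$ assigned to the coarse
part containing it, the last vertex of $Q$ that reaches $x$.
\end{enumerate}
Then $|K|=\Oh(b+wb+w^3)=\Oh(b^{3/2})$.

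Given $u$, choose an incident face, and let $Z'\subseteq Z$ be its fine and
coarse parts. From each side of $Z$ or $Z'$, put into $\Out(u)$ the first
vertex that belongs to $K$ and is reachable from $u$, if there is one. Add the
vertices of $T(u)$ assigned to $Z'$. This gives at most $6+12+3$ vertices.

Let $x\in T(u)$. We must show that some member of $\Out(u)$ reaches $x$, and we
may assume that $x$ is not assigned to $Z'$. Apply $(*)$ to $Z'$ if $x$ is
assigned to $Z$, and to $Z$ otherwise. We get a side $Q$ and a vertex $q$ on it
with $u\reach_D q\reach_D x$. The last vertex $q'$ of $Q$ that reaches $x$
belongs to $K$. It does not precede $q$, so $u$ reaches $q'$. The vertex of
$\Out(u)$ chosen on $Q$ therefore exists and does not come after $q'$. Hence it
reaches $x$.
\end{proof}

\subsection{Levels, Ranks and Runs}

A single deletion can destroy a side, so for
Theorem~\ref{thm:decremental} we need a more durable description. A \emph{run}
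of a subset of a linearly ordered set is a maximal block of consecutive
elements that all belong to the subset. We will reorder $X$ so that every
$T(u)$ has few runs. Planarity is used only through the next statement.

\begin{proposition}\label{pro:cross}
Let $x_1,x_2,x_3,x_4$ be distinct elements of $X$ in this cyclic order. Suppose
that $x_1,x_3\in T(u)$ and $x_2,x_4\in T(y)$. Then $T(y)$ contains $x_1$ or
$x_3$, and $T(u)$ contains $x_2$ or $x_4$.
\end{proposition}

\begin{proof}
Take directed paths from $u$ to $x_1$ and $x_3$, and from $y$ to $x_2$ and
$x_4$. The union of the first two contains an undirected path between $x_1$ and
$x_3$, which forms a cycle with $z$. The edges $zx_2$ and $zx_4$ leave $z$ on
different sides of this cycle. So one of the paths from $y$ shares a vertex
with one of the paths from $u$. Switching paths at that vertex gives both
conclusions.
\end{proof}

A \emph{dyadic interval} of length $2^s$ is a set of the form
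$\{i2^s,\dots,(i+1)2^s-1\}$. The \emph{level} $\lambda(y)$ of a vertex $y$ is
the least $s\ge0$ such that $T(y)$ is contained in a dyadic interval of length
$2^s$. Thus $\lambda(y)\le L$, where $L=\lceil\log b\rceil$.

Fix an integer $J\ge1$. Independently for each vertex $y$, toss a fair coin
until it shows tails or has shown heads $J$ times. The number of heads is the
\emph{rank} $\rho(y)$. Random ranks of this kind were used by
Cohen~\cite{Coh97} to estimate the sizes of reachable sets. The \emph{class} of
$x\in X$ is the lexicographic maximum
\[
  \max\{(\lambda(y),\rho(y)) : y\reach_D x\}.
\]
The vertices $y$ attaining it are the \emph{owners} of $x$. Every $x$ has an
owner, since it reaches itself. We sort $X$ by class, and within a class by the
original order.

\begin{lemma}\label{lem:runs}
With probability at least $1-b(|V(D)|+J)2^{-J}$, every set $T(u)$ has at most
$(L+1)(J+1)(4J+2)$ runs in this order.
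\end{lemma}

\begin{proof}
Fix $x\in X$. Let $Y$ be the set of vertices of maximum level among those that
reach $x$. This set does not depend on the ranks. Suppose that $x$ has more
than $J$ owners. Then either some vertex has rank $J$, or for some $j<J$ more
than $J$ vertices of $Y$ have rank at least $j$ and all of their next tosses
show tails. This has probability at most $(|V(D)|+J)2^{-J}$. So we may assume
that every $x\in X$ has at most $J$ owners.

Fix $u$, and let $C$ be the set of elements of some class $(s,j)$. It is enough
to show that $T(u)\cap C$ has at most $4J+2$ runs in $C$. Assume that it is
nonempty. The definition of a class gives $\lambda(u)\le s$. If $s=0$, then
$|T(u)|=1$ and we are done. Otherwise $T(u)$ is covered by two dyadic intervals
of length $2^{s-1}$. Let $W$ be one that meets $T(u)\cap C$, and let $a$ and
$a'$ be the least and greatest elements of $T(u)\cap C\cap W$.

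Call a run of $C\setminus T(u)$ in $C$ a \emph{gap} if it lies between $a$ and
$a'$. We show that there are at most $2J$ gaps, which suffices. In each gap
choose an element $x$ and an owner $y$ of $x$.

First, $y$ is an owner of $a$ or of $a'$. Indeed, $\lambda(y)=s$, so $T(y)$ has
an element $x'$ outside $W$. Now $a,x,a',x'$ are in cyclic order, and by
Proposition~\ref{pro:cross} the vertex $y$ reaches $a$ or $a'$. Both have class
$(s,j)=(\lambda(y),\rho(y))$.

Second, different gaps give different owners. Suppose that $y$ reaches elements
$x<x'$ of different gaps. There is $a''\in T(u)$ with $a<x<a''<x'$. By
Proposition~\ref{pro:cross}, the set $T(u)$ contains $x$ or $x'$, which is
false.

Since $a$ and $a'$ have at most $2J$ owners together, there are at most $2J$
gaps.
\end{proof}

Now let arcs be deleted from $D$, with the ranks and the numbering of $X$
fixed. Levels can only decrease, and the set of vertices reaching a given $x$
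can only shrink. This proves the following.

\begin{proposition}\label{pro:stable}
Under arc deletions, the class of an element of $X$ never increases. In
particular, it changes fewer than $(L+1)(J+1)$ times.
\end{proposition}

\section{Constant Query Time in Optimal Space}\label{sec:succinct}

In this section we prove Theorem~\ref{thm:succinct}. The layout, with two sizes
of pieces and a table for the smaller size, follows Blelloch and
Farzan~\cite{BF10}. Lemma~\ref{lem:hubs} is what lets a query pass from one
size to the next in constant time.

\begin{proposition}\label{pro:growth}
There is a constant $\gamma$ with $\log q_n=\gamma n+o(n)$.
\end{proposition}

\begin{proof}
Let $\gamma=\limsup(\log q_n)/n$, which is finite. Fix $s$, and let
$t=\lfloor n/(s+1)\rfloor$. Take planar digraphs $D_1,\dots,D_t$ on $s$
vertices each. Add a directed path $z_1\cdots z_t$, and an arc from $z_i$ to
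one vertex in each weak component of $D_i$. Add isolated vertices to reach a
total of $n$. The result is planar.

Its reachability relation, with the set $\{z_1,\dots,z_t\}$ marked, determines
the sequence of reachability relations of the $D_i$. Indeed, a weak component
of the unmarked part belongs to the last $D_i$ for which $z_i$ reaches one of
its vertices. Hence $q_n\binom nt\ge q_s^t$, and
\[
  \liminf_{n\to\infty}\frac{\log q_n}{n}\ge
  \frac{\log q_s-\log(e(s+1))}{s+1}.
\]
The right side tends to $\gamma$ along a suitable sequence of values of $s$.
\end{proof}

Apply Theorem~\ref{thm:division} with $r_1=\lceil\log^{12}n\rceil$ and
$r_2=\lceil\log^{1/3}n\rceil$. Call the pieces of $\mathcal R_1$ \emph{large}
and those of $\mathcal R_2$ \emph{small}. For every piece $P\in\mathcal R_i$,
apply Lemma~\ref{lem:hubs} to each of the facial sets forming $\partial P$,
both in $P$ and in its reverse. Taking unions, we get a set
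$K_P\supseteq\partial P$ of $\Oh(r_i^{3/4})$ \emph{hubs}. Each vertex $u$ of
$P$ gets sets $\Out_P(u),\In_P(u)\subseteq K_P$ of size $\Oh(1)$ such that,
within $P$:
\begin{enumerate}
\item $u$ reaches all of $\Out_P(u)$, and every boundary vertex reachable from
$u$ is reachable from a member of $\Out_P(u)$;
\item all of $\In_P(u)$ reach $u$, and every boundary vertex that reaches $u$
reaches a member of $\In_P(u)$.
\end{enumerate}

List the small pieces group by group. Give each vertex of $G$ a \emph{home},
namely a small piece containing it, and number the vertices in the order of
their homes. Use Theorem~\ref{thm:labels} to compute \emph{global labels} in
$G$ and \emph{local labels} in each large piece. Only the labels of hubs will
be kept. The oracle has four parts.

\smallskip\noindent
\emph{Records of large pieces.} For a large piece $Q$, store the global labels
of its hubs in an array. Pad these records to a common length. Their total size
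is $\Oh(nr_1^{-1/4}\log^2n)=\Oh(n/\log n)$ bits.

\smallskip\noindent
\emph{Records of small pieces.} Let $P$ be a small piece with $n_P$ vertices,
in the group of $Q$. Its record starts with a \emph{header}. This gives $n_P$,
the size of $K_P$, and the isomorphism type of $\reach_P$, the last in
$\lceil\log q_{n_P}\rceil$ bits. We identify $V(P)$ with the ordered ground set
of a fixed representative of this type, and the vertices with home $P$ are
numbered in that order. The header also lists the hubs, and tells for each
whether it is in $\partial P$ and whether its home is $P$. All other vertices
of $P$ have home $P$.

The header is followed by one entry for each $h\in K_P$. It holds the local
label of $h$ in $Q$, and the positions of the members of $\Out_Q(h)$ and
$\In_Q(h)$ in the record of $Q$. All entries have a common length of
$\Oh((\log\log n)^2)$ bits.

There are $o(n)$ small pieces, and $\sum_Pn_P=n+\Oh(n/\sqrt{r_2})$. So by
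Proposition~\ref{pro:growth}, the types take $\gamma n+o(n)=\log q_n+o(n)$
bits. Everything else in these records takes
$\Oh(nr_2^{-1/4}(\log\log n)^2)=o(n)$ bits.

\smallskip\noindent
\emph{A table.} A header has $\Oh(r_2)$ bits. For each header that occurs and
all indices $i,i'$, the table tells whether the $i$-th vertex with home $P$
reaches the $i'$-th one in $P$. For the $i$-th vertex $u$, it also gives sets
$\Out_P(u)$ and $\In_P(u)$ of least size satisfying (i) and (ii). These
conditions depend only on the header, and the least size is $\Oh(1)$. The table
has $2^{\Oh(r_2)}=o(n)$ bits.

\smallskip\noindent
\emph{Directories.} Store three binary strings by Theorem~\ref{thm:rank}. The
first has, for each small piece, a one followed by a zero for every vertex with
that home. The second marks the starts of the records of small pieces in their
concatenation. The third marks the first small piece of each group. Each string
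has length $\Oh(n)$ and $o(n)$ ones, so together they take $o(n)$ bits. Given
the number of a vertex, they locate its home, its index there, and both
relevant records in constant time.

\smallskip
To answer a query $(u,v)$, let $P,P'$ be the homes of $u,v$, in the groups of
$Q,Q'$. Answer yes if and only if one of the following tests succeeds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $P=P'$ and $u\reach_Pv$;
\item $Q=Q'$ and $h\reach_Qh'$ for some $h\in\Out_P(u)$ and
$h'\in\In_{P'}(v)$;
\item $g\reach_Gg'$ for some $g\in\Out_Q(h)$ and $g'\in\In_{Q'}(h')$, where
$h\in\Out_P(u)$ and $h'\in\In_{P'}(v)$.
\end{enumerate}
The tests use the table, the local labels and the global labels, respectively.
They involve $\Oh(1)$ pairs and take constant time.

If a test succeeds, then $u\reach_Gv$. Conversely, suppose that $u\reach_Gv$
and (a) fails. By Proposition~\ref{pro:exit} for $\mathcal R_2$, together with
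(i) and (ii), there are $h\in\Out_P(u)$ and $h'\in\In_{P'}(v)$ with
$h\reach_Gh'$. Now apply Proposition~\ref{pro:exit} for $\mathcal R_1$ to $h$
and $h'$. Its first outcome gives (b), and its second gives (c).

As for the construction time, all pieces have polylogarithmic size, so the hubs
are found in time $\Ot(n)$. There are only $2^{\Oh(r_2^2)}=n^{o(1)}$ adjacency
matrices on $\Oh(r_2)$ vertices, so the types and the table can be prepared by
exhaustive search. This proves Theorem~\ref{thm:succinct}.

\section{Polylogarithmic Queries under Deletions}\label{sec:decremental}

In this section we prove Theorem~\ref{thm:decremental}. Fix the tree of
Theorem~\ref{thm:tree}, and run the algorithm of Theorem~\ref{thm:scc} on every
piece. After a deletion, we update the pieces containing the affected edge,
children before parents.

\subsection{Maintaining the Orders}

Partition each $\partial A$ into $\Oh(1)$ facial sets, order each as in
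Lemma~\ref{lem:runs} with $D=A$, and concatenate. This is the \emph{out-order}
of $A$. The \emph{out-key} of $x\in\partial A$ consists of the index of its
facial set, its class and its original position. Keys are encoded as integers
of $\Oh(\log n)$ bits that sort $\partial A$ in the out-order. The
\emph{in-order} and \emph{in-keys} are defined in the same way in the reverse
of $A$.

We may assume that $c\ge2$. Take $J$ to be a sufficiently large multiple of
$\log n$. There are $\Ot(n)$ pieces and $\Oh(n)$ deletions. By
Lemma~\ref{lem:runs} and the union bound, the following holds with probability
at least $1-n^{-c}$, for some $\kappa=\Oh(\log^3n)$.
\begin{itemize}
\item[$(\dagger)$] Initially and after every deletion, for every piece $A$ and
every $u\in V(A)$, the set $\{x\in\partial A:u\reach_Ax\}$ has at most $\kappa$
runs in the out-order, and the set $\{x\in\partial A:x\reach_Au\}$ has at most
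$\kappa$ runs in the in-order.
\end{itemize}
We use $(\dagger)$ only to bound running times. If it fails, then the bounds
below hold with $n$ in place of $\kappa$. The update time is linear in
$\kappa$, so this case does not affect its expectation.

\begin{lemma}\label{lem:keys}
All keys can be maintained explicitly in total time $\Ot(n)$. Each key changes
$\Oh(\log^2n)$ times.
\end{lemma}

\begin{proof}
The second statement is Proposition~\ref{pro:stable}. For the first, we recall
how to maintain the set of vertices of $A$ reachable from a shrinking set of
sources, as in~\cite{IKLS17}. For each strong component still regarded as
reachable, count its sources and the arcs entering it from other such
components. When the count is zero, discard the component and update the counts
of its out-neighbors. This is correct because the strong components form an
acyclic digraph. After a split, the counts are restored by scanning the renamed
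vertices and their arcs. The total time is $\Ot(|E(A)|)$.

Fix a facial set $X$. For $0\le t<L$ and $\beta\in\{0,1\}$, run this procedure
in the reverse of $A$, with the elements of $X$ whose $t$-th binary digit is
$\beta$ as sources. The level $\lambda(y)$ is one more than the greatest $t$
for which both instances contain $y$, or $0$ if there is no such $t$. So we
know all levels. Next, for each pair $(s,j)$, run the procedure in $A$ with the
shrinking set of sources $\{y:(\lambda(y),\rho(y))\ge(s,j)\}$. The class of $x$
is the greatest pair whose instance contains $x$. In-keys are symmetric. In
all, a piece needs $\Oh(\log^2n)$ instances.
\end{proof}

\subsection{Maintaining the Separator Matrices}

For a piece $A$ with children $B_1,B_2$, let
$S_A=\partial B_1\cup\partial B_2$. For a leaf, let $S_A=V(A)$. In both cases
$\partial A\subseteq S_A$. Maintaining reachability matrices along a recursive
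decomposition in near-linear time is the main step in the work of
Karczmarz~\cite{Kar18}, and the next lemma, including its use of random
witnesses, is essentially his. We give a proof in the form that we need.

\begin{lemma}\label{lem:matrix}
The restrictions of $\reach_A$ to $S_A$, for all pieces $A$, can be maintained
explicitly in expected total time $\Ot(n)$.
\end{lemma}

\begin{proof}
Leaves are recomputed directly. Let $A$ be another piece and let $b=|S_A|$. It
is enough to spend expected total time $\Ot(b^2)$ on $A$, given the matrices
and keys of its children.

Let $H$ be the multidigraph on $S_A$ that has, for each child $B$, an arc $xy$
whenever $x,y\in\partial B$ are distinct and $x\reach_By$. It starts with
$\Oh(b^2)$ arcs and only loses arcs. Cutting a path where it passes from one
child to the other shows that $\reach_H$ agrees with $\reach_A$ on $S_A$. So
the strong components of $H$, called \emph{components} below, are the traces of
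those of $A$, and they inherit their names. A \emph{slot} is a pair $(B,y)$
with $B$ a child of $A$ and $y\in\partial B$. We maintain:
\begin{enumerate}
\item for each slot $(B,y)$, the runs of $\{x\in\partial B:x\reach_By\}$ in the
in-order of $B$;
\item for each component $C$ and child $B$, a balanced search tree, with
subtree sizes, on the in-keys of $C\cap\partial B$;
\item for each vertex $x$ and component $C$, the number of arcs from $x$ into
$C$.
\end{enumerate}
The loss of an arc costs $\Ot(1)$. A change of key or a renaming costs
$\Ot(b)$. So the total is $\Ot(b^2)$.

Now fix a source $a\in S_A$. We maintain a union $R$ of components that
contains all vertices reachable from $a$. Initially $R=S_A$. We store $R$ in
search trees as in (ii). A component $C\subseteq R$ is \emph{unsupported} if
$a\notin C$ and no arc enters $C$ from $R\setminus C$. At the start, and after
the changes caused by each deletion have been applied, we repeatedly remove
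from $R$ the unsupported component with the least name. When none is left, $R$
is exactly the set reachable from $a$. Note that the whole sequence of values
of $R$ is independent of all random choices.

It remains to recognize unsupported components. Let $C\subseteq R$ be a
component with $a\notin C$, and let $C^\circ\supseteq C$ be the component that
had the same name when that name was created. An arc entering $C$ from
$R\setminus C$ is \emph{inner} if its tail is in $C^\circ$, and \emph{outer}
otherwise.

For inner arcs, we use (iii) to keep count of the vertices of
$(C^\circ\setminus C)\cap R$ that have an arc into $C$. A vertex can be counted
only for its $\Oh(\log n)$ former names. For each of them it enters and leaves
the count at most once. This costs $\Ot(b)$ per source.

For outer arcs, $C$ has a list of slots. When its name is created, the list
contains all slots $(B,y)$ with $y\in C$. A slot is dropped when $y$ is
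renamed. For a slot on the list, put
\[
  \Gamma(B,y)=\{x\in(R\setminus C^\circ)\cap\partial B : x\reach_By\}.
\]
This set only shrinks. We keep at most one outer arc $xy$ as the \emph{witness}
of $C$. It is discarded when the arc is lost, when $x$ leaves $R$, or when $y$
is renamed. Pointers from arcs and vertices to the witnesses that use them
detect these events.

Whenever $C$ has no witness and its inner count is zero, take the first slot
$(B,y)$ on its list. As there are no inner arcs, we may replace $C^\circ$ by
$C$ in the definition of $\Gamma(B,y)$. So we can count the elements of
$\Gamma(B,y)$ in any part of a run from (i), by subtracting the count for $C$
from the count for $R$. By $(\dagger)$ there are at most $\kappa$ runs. Hence
in expected time $\Ot(\kappa)$ we can either choose a uniformly random
$x\in\Gamma(B,y)$, by binary search, or find that the set is empty. In the
first case $xy$ becomes the witness. In the second we drop the slot and try the
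next one. If the list runs out, then $C$ is unsupported.

Consider one slot under one name. We sample from it again only after the
previous sample has left $\Gamma(B,y)$. The order in which elements leave is
independent of the samples. So with probability at least $1/2$, at least half
of the current elements leave no later than the sampled one. The expected
number of samples is therefore $\Oh(\log n)$. There are at most $2b$ slots,
each under $\Oh(\log n)$ names. This gives expected time $\Ot(b)$ per source,
and $\Ot(b^2)$ for all sources.
\end{proof}

We store these matrices as sets of points in the plane. For each non-leaf piece
$A$ and all children $B,B'$ of $A$, possibly equal, we keep three sets. In each
of them, a pair $(x,x')$ with $x\reach_Ax'$ is represented by a key of $x$ and
a key of $x'$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $x\in\partial B$ and $x'\in\partial A$, with the out-keys of $B$ and $A$;
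\item $x\in\partial A$ and $x'\in\partial B'$, with the in-keys of $A$ and
$B'$;
\item $x\in\partial B$ and $x'\in\partial B'$, with the out-keys of $B$ and the
in-keys of $B'$.
\end{enumerate}
Each set is held in dynamic range trees. In time $\Oh(\log^2n)$ we can insert
or delete a point, or make a \emph{rectangle query}: find a point in a given
rectangle that is extreme in a given coordinate, or learn that there is none. A
matrix entry changes at most once, and a change of key moves $\Oh(|S_A|)$
points of these sets. By Lemmas~\ref{lem:keys} and~\ref{lem:matrix}, the
expected total update time is $\Ot(n)$.

\subsection{Answering a Query}

Let $(u,v)$ be a query. Choose a leaf $A_0$ containing $u$, and let
$A_0,A_1,\dots$ be its path to the root. Choose $A'_0,A'_1,\dots$ in the same
way for $v$. Let $d=\Oh(\log n)$ bound the lengths of these paths, and put
\[
  T_i=\{x\in\partial A_i:u\reach_{A_i}x\},\qquad
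  T'_i=\{x\in\partial A'_i:x\reach_{A'_i}v\}.
\]
If $A_0=A'_0$ and $u\reach_{A_0}v$, then we answer yes. Assume otherwise. By
Proposition~\ref{pro:exit}, applied repeatedly from the root down,
$u\reach_Gv$ if and only if
\begin{equation}\label{eq:meet}
  x\reach_Ax'\quad\text{for some } A=A_{i+1}=A'_{j+1},\ x\in T_i,\ x'\in T'_j.
\end{equation}
The same proposition, with the inclusion
$V(A_{i-1})\cap\partial A_i\subseteq\partial A_{i-1}$, gives
\begin{equation}\label{eq:step}
  T_i=\{x'\in\partial A_i : x\reach_{A_i}x'\text{ for some }x\in T_{i-1}\}
  \qquad(i\ge1).
\end{equation}

If we knew the runs of these sets, then rectangle queries would decide
\eqref{eq:meet}. However, rectangle queries find members of a set, and cannot
tell where a run ends. So we work with supersets, and correct a superset only
when it misleads us, as in learning from counterexamples~\cite{Ang88}.

We keep sets $N_i\subseteq\partial A_i\setminus T_i$, initially empty, and
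proceed in \emph{rounds}. A round constructs sets $U_i\supseteq T_i$ for
$i=0,1,\dots$, each given as a list of intervals of the out-order of $A_i$. Let
$U_0=T_0$, found directly and listed as singletons. Given $U_{i-1}$, let
\[
  Y_i=\{x'\in\partial A_i : x\reach_{A_i}x'\text{ for some }x\in U_{i-1}\}.
\]
Removing $N_i$ cuts the out-order into at most $|N_i|+1$ segments. In each
segment that meets $Y_i$, take the interval from the first to the last element
of $Y_i$ in that segment. Let $U_i$ be the union of these intervals. Their ends
are found by rectangle queries in a set of type (a), two for each segment and
each interval of $U_{i-1}$. By \eqref{eq:step}, $T_i\subseteq U_i$.

To \emph{trace} an element $x_i\in U_i$, we look for $x_{i-1}\in U_{i-1}$ with
$x_{i-1}\reach_{A_i}x_i$, then for $x_{i-2}$ in the same way, and so on,
without backtracking. If we arrive at $U_0$, then the trace \emph{succeeds},
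and $x_i\in T_i$. Otherwise it \emph{fails} at some $x_j\in U_j\setminus Y_j$.
Then $x_j\notin T_j$. We add $x_j$ to $N_j$ and begin a new round.

As soon as $U_i$ has been constructed, and before constructing $U_{i+1}$, we
trace both ends of each of its intervals. Symmetrically, we construct sets
$U'_j\supseteq T'_j$ using in-orders, sets $N'_j$ and the point sets of type
(b).

If no trace has failed, then we use the point sets of type (c) to look for a
pair $x,x'$ as in \eqref{eq:meet}, with $U_i,U'_j$ in place of $T_i,T'_j$. If
there is none, we answer no. If we find one, we trace $x$ and $x'$, and answer
yes if both traces succeed. Either answer is correct by \eqref{eq:meet}.

\begin{proposition}\label{pro:rounds}
If $(\dagger)$ holds, then each of the sets $N_j$ and $N'_j$ has fewer than
$\kappa$ elements at all times.
\end{proposition}

\begin{proof}
Suppose that a trace fails at $x_j\in U_j\setminus Y_j$. The ends of the
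intervals of $U_j$ lie in $Y_j$, so this is not a trace started at one of them.
Hence all these ends have already been traced successfully in the current
round, and they belong to $T_j$.

Thus $x_j$ lies strictly between two elements of $T_j$, within an interval that
contains no element of $N_j$. So the run of $\partial A_j\setminus T_j$
containing $x_j$ lies between two runs of $T_j$ and contains no earlier element
of $N_j$. There are fewer than $\kappa$ runs of $\partial A_j\setminus T_j$
between runs of $T_j$. The argument for $N'_j$ is the same.
\end{proof}

Every round but the last enlarges one of these sets, so there are
$\Oh(d\kappa)$ rounds. Each $U_i$ and $U'_j$ has $\Oh(\kappa)$ intervals. A
round makes $\Oh(d\kappa)$ traces, each using $\Oh(d\kappa)$ rectangle queries,
and this dominates its cost. The query time is therefore
\[
  \Oh(d^3\kappa^3\log^2n)=\Oh(\log^{14}n).
\]
This proves Theorem~\ref{thm:decremental}. Note that a query does not modify
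the oracle, as required in Section~\ref{sec:bottleneck}.

\section{AI usage}

This paper, including its proofs, was written by an AI system.

\end{document}
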